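\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide,xspace,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Gb}{\mathbf{G}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\tdlc}{t.d.l.c.\@\xspace}
\newcommand{\defbold}{\textbf}
\newcommand{\ssl}{/\!\!/}
\newcommand{\inv}{^{-1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sub}{\mathrm{Sub}}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}

\title[The Margulis--Zimmer conjecture over function fields]{Totally disconnected completions of arithmetic groups and the Margulis--Zimmer conjecture over function fields}
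\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an $S$-arithmetic group of $S$-rank at least two over a global function field. We show that every commensurated subgroup of $\Gamma$ is finite or $S'$-arithmetic for some $S'\subseteq S$. This proves the Margulis--Zimmer conjecture in positive characteristic, for uniform and non-uniform lattices alike. As a consequence, we determine all totally disconnected locally compact completions of $\Gamma$ up to a compact normal subgroup.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A subgroup $\Lambda$ of a group $\Gamma$ is \defbold{commensurated} if $\Lambda\cap\gamma\Lambda\gamma\inv$ has finite index in $\Lambda$ for all $\gamma\in\Gamma$. A \defbold{completion} of $\Gamma$ is a homomorphism with dense image into a totally disconnected locally compact (\tdlc) group. The preimage of a compact open subgroup is commensurated, and Reid and Wesolek \cite{RW} showed that it determines the completion up to a compact normal subgroup. To find all completions of a group, one must therefore classify its commensurated subgroups.

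For $S$-arithmetic groups of higher rank, Margulis and Zimmer proposed the answer in the late 1970s: the only infinite commensurated subgroups should be the $S'$-arithmetic ones, for $S'\subseteq S$. See \cite{SW} and \cite[Conjecture~1.4]{FMvL}, where the problem is stated over all global fields. The purpose of this paper is to solve it over function fields.

Earlier results rest on unipotent elements. In characteristic zero, the cases proved by Venkataramana \cite{Ven} and Shalom--Willis \cite{SW} were recently extended by Shalom, Venkataramana and Willis \cite{SVW} to all non-uniform lattices in higher rank real Lie groups. In positive characteristic, \cite{SVW} treats Chevalley groups of rank at least two when $|S|=1$. Fisher, Mj and van Limbeek \cite{FMvL} treat subgroups that are normal in a lattice. These results leave open every uniform lattice (cf.\ \cite[Problem~7.1]{CM}), as well as groups such as $\SL_2(\mathbb F_q[t,t\inv])$.

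\subsection{Statement of results}

Let $k$ be a global function field and let $\Gb$ be an absolutely almost simple, simply connected $k$-group. Let $S$ be a finite set of places of $k$, with ring of $S$-integers $\mc O_S$. A subgroup of $\Gb(k)$ is \defbold{$S$-arithmetic} if it is commensurate with $\Gb(\mc O_S)$. The \defbold{$S$-rank} of $\Gb$ is the sum of its $k_v$-ranks over $v\in S$. We write $G_v:=\Gb(k_v)$.

\begin{thm}[see Theorem~\ref{thm:main}]\label{thm:intro}
Suppose that $\Gb$ has $S$-rank at least two and that $\Gamma\le\Gb(k)$ is $S$-arithmetic. Then every commensurated subgroup of $\Gamma$ is finite or $S'$-arithmetic for some non-empty $S'\subseteq S$.
\end{thm}

In particular, if $|S|=1$, then every commensurated subgroup is finite or of finite index. This applies for instance to the uniform arithmetic lattices of $\SL_n(\mathbb F_q(\!(t)\!))$ for $n\ge3$.

\begin{cor}[see Corollary~\ref{cor:completions}]
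Let $\phi:\Gamma\to H$ be a completion of such a group. Then either $H$ is discrete and $\ker\phi$ is finite, or $H$ has a compact normal subgroup with quotient $\prod_{v\in T}G_v/Z(G_v)$ for some possibly empty $T\subsetneq S$.
\end{cor}

We do not treat number fields, as the proof uses throughout that every place is non-archimedean. The only automorphic input is property $(\tau)$, which is needed only at places where $\Gb$ has rank one.

The argument concerns the action of $\Gamma$ on the compact open subgroups of a completion $H$, with distance given by the logarithm of the index. In \S\ref{sec:stable} we measure the drift of this action along a diagonal element by a Haar measure cocycle. In \S\ref{sec:vanishing} we show that the drift vanishes if $\Lambda$ is unbounded at every place: elements of $\Lambda$ provide shortcuts, and a long chain of them is incompatible with the cocycle. Property (T) for $H$ then settles this case (\S\ref{sec:unbounded}). If $\Lambda$ is bounded at some place, we show that a certain open subgroup of $H$ is amenable and has property (T) (\S\ref{sec:bounded}).

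Several of the ideas have antecedents. Combining zero exponents with property (T) goes back to Zimmer \cite{Zim}, and combining amenability with property (T) to Margulis \cite{Mar}. Section~\ref{sec:stable} is modeled on the description of Willis's scale \cite{Wil} by contraction groups \cite{BW}. The use of a commuting group to trivialize a cocycle, and the proof of Proposition~\ref{prop:T}, follow Shalom \cite{Sh} and Creutz--Shalom \cite{CS}. The map from $H$ onto a local group used in \S\ref{sec:bounded} is also central to \cite{FMvL}.

\section{Preliminaries}

The letter $C$ denotes constants that may change from line to line. Haar measures on compact groups are probability measures. If a compact group $V$ acts on a Banach space, $P_V$ denotes averaging over $V$.

\subsection{Completions}

If $\Lambda$ is commensurated in a countable group $\Gamma$, the Schlichting completion $\Gamma\ssl\Lambda$ is a second countable completion in which $\Lambda$ is the preimage of a compact open subgroup \cite[\S\S5--6]{RW}. We usually suppress the completion map from the notation.

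Let $H$ be a second countable \tdlc group. We write $\U(H)$ for its countable set of compact open subgroups, and $\Sub(H)$ for the Chabauty space of closed subgroups. For $V,W\in\U(H)$ and $E\in\Sub(H)$, set
\[
d_E(V,W):=\log|E\cap V:E\cap V\cap W|,\qquad \beta_E(V,W):=d_E(W,V)-d_E(V,W),
\]
and $d:=d_H$. Then $d_E\le d$, and $d$ satisfies the triangle inequality. If $m_E$ is a Haar measure on $E$, then
\[
\beta_E(V,W)=\log m_E(E\cap W)-\log m_E(E\cap V),
\]
so $\beta_E(V,W)+\beta_E(W,W')=\beta_E(V,W')$. Since $e^{d_E(V,W)}$ counts the cosets of $W$ that meet $E\cap V$, the function $d_E(V,W)$ is continuous in $E$.

\begin{lem}\label{lem:average}
Let $H$ act continuously by affine isometries on a Banach space, let $\Gamma\le H$ be dense, and let $U\in\U(H)$. If $\|\gamma\xi_n-\xi_n\|\to0$ for every $\gamma\in\Gamma$, then $\|hP_U\xi_n-P_U\xi_n\|\to0$ uniformly for $h$ in compact sets.
\end{lem}

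\begin{proof}
For $W\le V$ in $\U(H)$, write $V=\bigsqcup_jW\lambda_j$ with $\lambda_j\in\Gamma$. Then $P_V$ is the average of the maps $P_W\lambda_j$, so $\|P_V\xi_n-P_W\xi_n\|\to0$. The same limit therefore holds for any two members of $\U(H)$. Now $\gamma P_U\xi_n=P_{\gamma U\gamma\inv}\gamma\xi_n$, and each compact set is covered by finitely many cosets $\gamma U$.
\end{proof}

\subsection{Arithmetic groups}\label{sec:arith}

From now on $\Gamma$ is as in Theorem~\ref{thm:intro}. Deleting from $S$ the places at which $G_v$ is compact does not change the commensurability class of $\Gamma$, so we assume that there are none. Put $G:=\prod_{v\in S}G_v$ and $Y:=\Gamma\bs G$. Integrals over $Y$ are taken with respect to the invariant probability measure, and we write $(\pi(g)F)(x):=F(xg)$.

The following facts can be found in \cite{Mar}. The group $\Gamma$ is a finitely generated, Zariski dense lattice in $G$, with dense projection to every proper subproduct. Its infinite normal subgroups have finite index; in particular its abelianization is finite, so its completions are unimodular. Proper normal subgroups of $G_v$ are finite and central. By the Howe--Moore theorem, a vector in a unitary representation of $G_v$ that is fixed by an unbounded subgroup is fixed by $G_v$.

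For each $v\in S$, choose a maximal $k_v$-split torus, a system of positive roots, and a faithful representation of $\Gb$ over $k_v$ in which the torus is diagonal. Let $|g|_v$ be the least $m\ge0$ such that $\varpi_v^mg_v^{\pm1}$ are integral matrices, where $\varpi_v$ is a uniformizer. Put
\[
|g|:=\sum_{v\in S}|g|_v,\qquad \rho(x):=\min_{\gamma\in\Gamma}|\gamma\inv x|.
\]
By Lubotzky--Mozes--Raghunathan \cite{LMR}, the word length of $\gamma\in\Gamma$ is at most $C(1+|\gamma|)$.

The factors of $G$ have $r\ge2$ simple roots in total. Let $a_1,\dots,a_r$ be the values at uniformizers of non-zero multiples of the fundamental coweights, with signs chosen so that $u\mapsto a_j\inv ua_j$ does not expand the positive root groups. Let $A^+$ be the monoid they generate. The Cartan decomposition gives $G=\Omega A^+\Omega$ with $\Omega$ compact.

For $R\ge0$, let $K(R)$ be the principal congruence subgroup of $G$ of level $R+R_0$, where $R_0$ is large enough that $K:=K(0)$ meets $\Gamma$ trivially. Thus $gK(R+2|g|)g\inv\le K(R)$. The group $K$ has an Iwahori factorization $K=K^-K^0K^+$, in which every $h\in A^+$ centralizes $K^0$ and satisfies $h\inv K^+h\le K^+$ and $hK^-h\inv\le K^-$. The same holds for each $K(R)$. The function
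\[
\nu(h):=\log|K^-:hK^-h\inv|=\log|K:K\cap hKh\inv|
\]
is additive on $A^+$ and comparable to $|h|$.

Fix $a=a_j$, say $a\in G_v$. Let $L$ be its centralizer in $G$, and put $Q^u:=\{u\mid a^{-n}ua^n\to1\}$ and $Q:=LQ^u$. Then $Q$ is a maximal parabolic subgroup containing $K^0K^+$. As $r\ge2$, the group $L$ contains a closed non-amenable subgroup of one of the factors. On $A^+$ we have $\nu=\nu_L+\nu_Q$, where
\[
\nu_L(h):=\log|K^-\cap L:h(K^-\cap L)h\inv|
\]
and $\nu_Q:L\to\Rb$ is the logarithm of the modulus of conjugation on $Q^u$. Every continuous homomorphism $L\to\Rb$ is a multiple of $\nu_Q$. Moreover $\nu_L(a)=0$, $\nu_L(a_i)>0$ for $i\ne j$, and $\nu_Q(h)$ is comparable to $|h|_v$ on $A^+$.

\subsection{Spectral gap}\label{sec:gap}

We use the following fact: \emph{for each $v\in S$, the group $G_v$ has no almost invariant vectors in $L^2_0(Y)$.} If $G_v$ has rank at least two, this follows from property (T). In general, for a congruence subgroup $\Gamma_c$, it is property $(\tau)$ over function fields \cite{MT}; see also \cite{AGP} for non-uniform lattices.

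The fact passes from $\Gamma_c$ to a normal subgroup $\Gamma$ of finite index, and hence to all $S$-arithmetic groups (cf.\ \cite[Lemma~3.1]{KM}). Indeed, $G_v$ is ergodic on $Y$, so otherwise there is an asymptotically invariant orthonormal sequence $(f_n)$. The functions $\sum_{\gamma\in\Gamma_c/\Gamma}f_n(\gamma x)\ol{f_{n'}(\gamma x)}$ on $\Gamma_c\bs G$ are asymptotically invariant in $L^1$, so they are close to their means. For a suitable $x$, arbitrarily many of the vectors $(f_n(\gamma x))_{\gamma\in\Gamma_c/\Gamma}$ are then nearly orthogonal and of nearly equal norm, which is impossible.

It follows that some tensor power of $L^2_0(Y)$ is tempered as a representation of $G_v$; see \cite{CHH} and \cite[\S2]{AGP}. We record the standard consequences.
\begin{enumerate}[(G1)]
\item No closed non-amenable subgroup of $G_v$ has almost invariant vectors in $L^2_0(Y)$.
\item For $V\in\U(G_v)$, the norm of $P_V\pi(g)P_V$ on $L^2_0(Y)$ tends to $0$ as $g\to\infty$ in $G_v$. There is also $\theta>0$ such that, on $L^2_0(Y)$,
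\[
\|P_{K(R)}\pi(g)P_{K(R)}\|\le Ce^{CR-\theta|g|}\qquad(g\in G,\ R\ge0).
\]
\item The Lipschitz function $\rho$ on $Y$ has an exponential tail, so all its moments are finite.
\end{enumerate}

\subsection{Commensurated subgroups}

\begin{lem}\label{lem:comm}
Let $\Lambda\le\Gamma$ be infinite and commensurated.
\begin{enumerate}[(1)]
\item If $\Lambda$ is unbounded in $G_v$, then it contains an element $\lambda$ with $\liminf_m|\lambda^m|_v/m>0$.
\item $\Lambda$ contains a free group of rank two.
\item If $\Lambda$ is bounded in $G_w$, then its closure in $G_w$ is open.
\end{enumerate}
\end{lem}

\begin{proof}
The identity component of the Zariski closure of $\Lambda$ is normalized by $\Gamma$, so $\Lambda$ is Zariski dense. An unbounded Zariski dense subgroup of $G_v$ contains an element with an adjoint eigenvalue of absolute value greater than $1$ \cite[Lemma~1]{Pr}, which gives (1). Being infinite and discrete in $G$, the group $\Lambda$ is unbounded at some place, so it has an element of infinite order. It is thus not soluble-by-locally finite, and (2) is the Tits alternative \cite{Tits}.

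For (3), note that $|S|\ge2$, so $\Gamma$ is dense in $G_w$. Let $B$ be the closure of $\Lambda$ in $G_w$. Pink \cite[Theorem~0.2]{Pink} attaches to $B$ a closed subfield $F\subseteq k_w$ of finite index, an adjoint absolutely simple $F$-group $\mathbf B$, and an isogeny from $\mathbf B_{k_w}$ to the adjoint group of $\Gb$. The image of $\mathbf B(F)$ contains that of $B$, and under the induced map $\iota:\widetilde{\mathbf B}(F)\to G_w$ of simply connected groups, $\ol{[B,B]}$ is the image of an open subgroup. These data are unique up to isomorphism and are unchanged on passing to an open subgroup of $B$. Since $\Gamma$ commensurates $B$, it normalizes the infinite closed subgroup $\iota(\widetilde{\mathbf B}(F))$. This subgroup is then normal in $G_w$, so $\iota$ is surjective. Hence $\iota$ is open, and so is $B$.
\end{proof}

\section{Stable subgroups and the drift}\label{sec:stable}

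In this section and the next, $H$ is a second countable completion of $\Gamma$, and $U\in\U(H)$ is fixed. The group $\Gamma$ acts on $\Sub(H)$ by conjugation.

By the choice of $K$, the group $\Gamma$ acts freely on the set of cosets $xK(2j)$ with $\rho(x)=j$. Choosing orbit representatives, we obtain a $\Gamma$-equivariant map $x\mapsto\gamma(x)$ from $G$ to $\Gamma$ that is constant on each coset $xK(2\rho(x))$ and satisfies $|\gamma(x)\inv x|=\rho(x)$. Put
\[
U(x):=\gamma(x)U\gamma(x)\inv,\qquad \delta(x,y):=\max_{k,k'\in K}d\big(U(xk),U(yk')\big).
\]
The function $\delta$ is $\Gamma$-invariant and satisfies the triangle inequality. It is symmetric because $H$ is unimodular. By \cite{LMR},
\begin{equation}\label{eq:delta}
\delta(x,y)\le C\big(1+\rho(x)+|x\inv y|\big).
\end{equation}

\begin{defn}
The \defbold{drift} of $h\in A^+$ is $\kappa(h):=\lim_n\frac1n\int_Y\delta(x,xh^n)\,dx$.
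\end{defn}

The drift is subadditive, and $\kappa(h^m)=m\kappa(h)$. Each $h\ne1$ acts ergodically on $Y$, so by Kingman's theorem $\delta(x,xh^n)/n\to\kappa(h)$ in $L^1(Y)$.

Fix $a=a_j$, with $L$ and $Q$ as in \S\ref{sec:arith}.

\begin{prop}\label{prop:stable}
There is a $\Gamma$-equivariant Borel map $E:G\to\Sub(H)$ with the following properties.
\begin{enumerate}[(1)]
\item Each $E(x)$ is amenable.
\item For every $z\in Q$, we have $E(xz)=E(x)$ almost everywhere.
\item $\int_Y\beta_{E(x)}(U(x),U(xa))\,dx=\kappa(a)$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\kappa:=\kappa(a)$. Let $\mc V$ be the set of maps $V(x)=\bigcap_{z\in Z}U(xz)$, for $Z\subseteq L$ finite and non-empty. For $V\in\mc V$, the functions $d(U(x),V(x))$ and $d(V(x),U(x))$ are integrable on $Y$. Omitting $x$ from the notation, put
\[
V_n:=V(xa^n),\qquad V_{[m,n]}:=\bigcap_{m\le i\le n}V_i,\qquad E_V:=\ol{\bigcup_{m\ge0}V_{[m,\infty)}}.
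\]
Then $E_V(xa)=E_V(x)$, and $E_V(x)$ is amenable, being the closure of an increasing union of compact groups. Let $D(n):=\int d(V_0,V_n)$, so that $D(n)/n\to\kappa$. Since $H$ is unimodular and $a$ preserves the measure, also $D(n)=\int d(V_n,V_0)$. We claim that
\begin{equation}\label{eq:claim}
\int\beta_{E_V}(V_0,V_1)=\kappa.
\end{equation}

First, $d_{E_V}(V_0,V_n)$ is the increasing limit of $d_{V_{[m,\infty)}}(V_0,V_n)$ as $m\to\infty$, and
\[
d_{V_{[m,\infty)}}(V_0,V_n)\le\log|V_0\cap V_m:V_0\cap V_n\cap V_m|\le d(V_0,V_n)+d(V_n,V_m)-d(V_0,V_m).
\]
For $m>n$, the right side has integral $D(n)+D(m-n)-D(m)$. As $\limsup_m(D(m)-D(m-n))\ge\kappa n$, monotone convergence gives
\[
\int d_{E_V}(V_0,V_n)\le D(n)-\kappa n=o(n).
\]

Next, the numbers $e_m:=\int\log|V_{[1,m]}:V_{[0,m]}|$ decrease to $e_\infty:=\int\log|V_{[1,\infty)}:V_{[0,\infty)}|$. By invariance,
\[
\int\log|V_{[n,\infty)}:V_{[0,\infty)}|=ne_\infty,\qquad \int\log|V_n:V_{[0,n]}|=e_1+\dots+e_n=ne_\infty+o(n).
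\]
Since $V_{[n,\infty)}\le E_V\cap V_n$, we have
\begin{align*}
d_{E_V}(V_n,V_0)&\ge\log|V_{[n,\infty)}:V_{[0,\infty)}|-\log|V_{[n,\infty)}\cap V_0:V_{[0,\infty)}|\\
&\ge\log|V_{[n,\infty)}:V_{[0,\infty)}|-\log|V_n\cap V_0:V_{[0,n]}|\\
&=\log|V_{[n,\infty)}:V_{[0,\infty)}|-\log|V_n:V_{[0,n]}|+d(V_n,V_0).
\end{align*}
Thus $D(n)-o(n)\le\int d_{E_V}(V_n,V_0)\le D(n)$. Hence $n\int\beta_{E_V}(V_0,V_1)=\int\beta_{E_V}(V_0,V_n)=\kappa n+o(n)$, which proves \eqref{eq:claim}.

Replacing $V_0,V_1$ by $U(x),U(xa)$ changes the integrand in \eqref{eq:claim} by the coboundary of an integrable function. So $E_V$ satisfies (3). It is also invariant under each $u\in Q^u$. Indeed, $a^{-n}ua^n$ tends to $1$ exponentially fast, while $\rho(xa^nz)=o(n)$ for each $z\in L$ and almost every $x$. Therefore $V(xua^n)=V(xa^n)$ for all large $n$.

The family $\{E_V\mid V\in\mc V\}$ is directed downwards, so it has an essential infimum $E$, which is the intersection of a decreasing sequence of its members. Then $E$ satisfies (1), is $Q^u$-invariant, and satisfies (3) by dominated convergence. Right translation by $z\in L$ permutes the family, since $z$ commutes with $a$. It therefore preserves $E$.
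\end{proof}

\begin{prop}\label{prop:potential}
Let $\chi:L\to\Rb$ be the multiple of $\nu_Q$ with $\chi(a)=\kappa(a)$. There is a $(K\cap Q)$-invariant real function $f\in L^2(Y)$ such that for every $z\in L$,
\[
f(x)-f(xz)\ge\chi(z)-\delta(x,xz)\qquad\text{almost everywhere.}
\]
\end{prop}

\begin{proof}
For $z\in Q$, put $c(z)(x):=\beta_{E(x)}(U(x),U(xz))$. By \eqref{eq:delta} and (G3), $c$ is a locally bounded map $Q\to L^2(Y)$. By Proposition~\ref{prop:stable}(2), it is a cocycle: $c(zz')=c(z)+\pi(z)c(z')$. Its mean $\int_Yc(z)$ is a measurable homomorphism. By Proposition~\ref{prop:stable}(3), this homomorphism equals $\chi$ on $L$; we denote it by $\chi$ on all of $Q$. Let $c_0:=c-\chi$.

By (G1), there is a compactly supported probability measure $\mu$ on $L$ with $\|\pi(\mu)\|<1$ on $L^2_0(Y)$. Put $f_0:=(\pi(\mu)-1)\inv\int c_0(z)\,d\mu(z)$. For $z\in L$, the relation $az=za$ gives
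\[
(\pi(z)-1)c_0(a)=(\pi(a)-1)c_0(z).
\]
Integrating against $\mu$, we obtain $c_0(a)=(\pi(a)-1)f_0$. Thus the cocycle $c_1(z):=c_0(z)-(\pi(z)-1)f_0$ vanishes at $a$, and so $c_1(z)=\pi(a^n)c_1(a^{-n}za^n)$ for all $z\in Q$. For $z\in L$, this says that $c_1(z)\in L^2_0(Y)$ is $a$-invariant, hence zero. For $z\in Q^u$, the right side tends to $0$ in measure, so again $c_1(z)=0$. We conclude that
\[
f_0(xz)-f_0(x)+\chi(z)=\beta_{E(x)}(U(x),U(xz))\le d(U(x),U(xz))\qquad(z\in Q).
\]
As $\chi$ vanishes on $K\cap Q$, it follows that $f_0(xk)-f_0(xzk')\ge\chi(z)-\delta(x,xz)$ for almost all $x\in Y$ and $k,k'\in K\cap Q$. Take $f:=P_{K\cap Q}f_0$.
\end{proof}

\section{Vanishing of the drift}\label{sec:vanishing}

Let $\Lambda$ be the preimage of $U$ in $\Gamma$. Our goal in this section is the following.

\begin{thm}\label{thm:drift}
If $\Lambda$ is unbounded in $G_v$ for every $v\in S$, then $\kappa(a_j)=0$ for all $j$.
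\end{thm}

We will build a density on $Y$ whose points meet many shortcuts along their forward orbit. By Proposition~\ref{prop:potential}, the function $f$ is large on average against this density. On the other hand, the density becomes bounded in $L^2$ after averaging over $K\cap L$.

\subsection{The Markov property}

For $h\in A^+$ and $\psi\ge0$ invariant under $K\cap hKh\inv$, define $T_{\psi,h}F:=P_K(\psi\cdot\pi(h)F)$.

\begin{lem}\label{lem:markov}
Let $h_1,\dots,h_n\in A^+$, let $\psi_i\ge0$ be invariant under $K\cap h_iKh_i\inv$, and let $F\ge0$ be invariant under $K^0K^+$. Then
\[
\int_YF(xh_1\cdots h_n)\prod_{i=1}^n\psi_i(xh_1\cdots h_{i-1})\,dx=\int_YT_{\psi_1,h_1}\cdots T_{\psi_n,h_n}P_KF.
\]
The same holds with $K(R)$ in place of $K$.
\end{lem}

\begin{proof}
The group $K\cap hKh\inv$ contains $K^0K^+$ and $hK^-h\inv$. Hence $\psi\cdot\pi(h)F$ is again $K^0K^+$-invariant. Its average over $hK^-h\inv\le K$ is $\psi\cdot\pi(h)P_{K^-}F=\psi\cdot\pi(h)P_KF$. So $P_K(\psi\cdot\pi(h)F)=T_{\psi,h}P_KF$, and the lemma follows by induction.
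\end{proof}

If $\psi_1,\dots,\psi_J\ge0$ are $K(R)$-invariant, the operators at level $R$ are $\psi_i\,P_{K(R)}\pi(h)P_{K(R)}$. Replacing the factors $P_{K(R)}\pi(h)P_{K(R)}$ one at a time by the projection onto the constants, we deduce from (G2) that for $h\in A^+$,
\begin{equation}\label{eq:mixing}
\Big|\int_Y\prod_{i=1}^J\psi_i(xh^{i-1})\,dx-\prod_{i=1}^J\int_Y\psi_i\Big|\le CJe^{CR-\theta|h|}\prod_{i=1}^J\|\psi_i\|_\infty .
\end{equation}

\subsection{Shortcuts}

\begin{lem}\label{lem:loops}
Suppose that $a=a_j$ lies in $G_v$ and that $\Lambda$ is unbounded in $G_v$. There are $\eps,C_1>0$ with the following property. For all large $n$, there exist $l\in A^+$ and a $(K\cap lKl\inv)$-invariant function $\varphi\ge0$ on $Y$, of integral $1$, such that:
\begin{enumerate}[(a)]
\item $|l|\le C_1n$ and $\nu_Q(l)\ge\eps n$;
\item $\varphi\le e^{\nu(l)-\eps n}$;
\item $P_K\varphi\le C_1$ and $P_K\pi(l\inv)\varphi\le C_1$;
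\item $\delta(x,xl)\le C_1$ whenever $\varphi(x)\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a ball of radius $n$ in a free subgroup of $\Lambda$, and multiply it by a suitable power of the element in Lemma~\ref{lem:comm}(1). This gives $3^n$ elements $\lambda\in\Lambda$ with $n\le|\lambda|_v\le|\lambda|\le Cn$. Each lies in a set $\omega KlK\omega'$, where $\omega,\omega'$ range over a fixed finite set and $l$ over polynomially many elements of $A^+$. For large $n$, one of these sets contains a family $\Lambda_n$ of $2^n$ of our elements. Its $l$ satisfies (a), since $\nu_Q(l)$ is comparable to $|l|_v$.

For $\lambda\in\Lambda_n$, the set $B_\lambda:=\{x\in\omega K\mid xl\in\lambda\omega'^{-1}K\}$ is a left coset of $K\cap lKl\inv$. A given $x$ lies in boundedly many $B_\lambda$, and $\omega K\to Y$ is boundedly many to one. So the image $B\subseteq Y$ of $\bigcup_{\lambda}B_\lambda$ has measure at least $C\inv2^ne^{-\nu(l)}$. Let $\varphi$ be the normalized indicator function of $B$. Then (b) holds for $\eps<\log2$ and large $n$.

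The functions $\varphi$ and $\pi(l\inv)\varphi$ are supported on the single $K$-orbits $\Gamma\omega K$ and $\Gamma\omega'^{-1}K$, which gives (c). Finally, $\delta(1,\lambda)$ is bounded for $\lambda\in\Lambda$, because $\lambda$ normalizes $U$. For $x\in B_\lambda$, we have $\delta(x,xl)=\delta(\omega,\lambda\omega'^{-1})$, so (d) follows from the triangle inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:drift}}

Suppose that $s:=\max_j\kappa(a_j)/\nu(a_j)$ is positive, and let $a$ be an $a_j$ attaining the maximum. Take $f$ and $\chi$ from Proposition~\ref{prop:potential}. As $\nu(a)=\nu_Q(a)$, we have
\begin{equation}\label{eq:extremal}
\chi=s\nu_Q,\qquad \kappa\le s\nu=s\nu_Q+s\nu_L\quad\text{on }A^+.
\end{equation}

We will fix a large integer $J$ and then let $n\to\infty$. The constants $C_1,\dots,C_4$ do not depend on $J$ or $n$. Take $l$ and $\varphi$ from Lemma~\ref{lem:loops}. Put $b:=a_1\cdots a_r$, so that $\nu_L(b)>0$, and let $g$ be the least positive power of $b$ with
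\begin{equation}\label{eq:g}
\nu_L(g)\ge J\nu_Q(l)-\tfrac12J\eps n .
\end{equation}
The exponent of this power is comparable to $n$. Let $T$ be a large multiple of $n$, the multiple depending on $J$, and set
\[
g_i:=g(la^T)^{i-1},\qquad z:=g_{J+1},\qquad \Phi(x):=\prod_{i=1}^J\varphi(xg_i).
\]

\medskip\noindent\textbf{Step 1: $\int\Phi\to1$, and $\|P_{K\cap L}\Phi\|_2$ stays bounded.}
For $k\in K\cap L$, put $h_i:=g_i\inv kg_i$ and $\psi_i:=\varphi\cdot\pi(h_i)\varphi$. Then $\Phi(xk)\Phi(x)=\prod_i\psi_i(xg_i)$. Since $k$ commutes with $a$, the element $h_i$ does not depend on $T$, and $|h_i|\le CJn$. Thus $\psi_i$ is $K(CJn)$-invariant and bounded by $e^{Cn}$. If $T/n$ is large enough, \eqref{eq:mixing} gives $\int\Phi\to1$ and
\[
\|P_{K\cap L}\Phi\|_2^2=\int_{K\cap L}\prod_{i=1}^J\langle\pi(h_i)\varphi,\varphi\rangle\,dk+o(1).
\]

By Lemma~\ref{lem:loops}(b), each factor is at most $e^{\nu(l)-\eps n}$. By (G2), there is $C_2$ such that the $i$-th factor is at most $2$ when $|h_i|>C_2n$. Let $j=j(k)$ be the largest index with $|h_j|\le C_2n$, or $j=0$ if there is none. The product is then at most $2^Je^{j(\nu(l)-\eps n)}$.

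The ball of radius $C_2n$ in $G$ is covered by $e^{C_3n}$ cosets of $K$. So for $j\ge1$, the set of $k$ with $j(k)=j$ is covered by $e^{C_3n}$ cosets of $K\cap L\cap g_jKg_j\inv$. This subgroup has index at least $e^{\nu_L(g_j)}$ in $K\cap L$, and $\nu_L(g_j)=\nu_L(g)+(j-1)\nu_L(l)$. The set therefore has measure at most $\exp(C_4n-\nu_L(g)-j\nu_L(l))$. Since $\nu(l)-\nu_L(l)=\nu_Q(l)\ge\eps n$, we obtain
\[
\|P_{K\cap L}\Phi\|_2^2\le2^J\Big(1+J\exp\big(C_4n+J(\nu_Q(l)-\eps n)-\nu_L(g)\big)\Big)+o(1).
\]
By \eqref{eq:g}, the exponent is at most $C_4n-\frac12J\eps n$. We now fix $J\ge2C_4/\eps$, which proves the claim.

\medskip\noindent\textbf{Step 2: the remaining segments are typical.}
On $K$-invariant functions, the operator $T_{\varphi,l}$ has norm at most $C_1$ in both $L^1$ and $L^\infty$, by Lemma~\ref{lem:loops}(c). The operators $T_{1,h}$ are contractions in both norms, and $T_{\psi,h}$ maps $L^\infty$ to $L^1$ with norm at most $\|\psi\|_1$.

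We apply Lemma~\ref{lem:markov} to the sequence $g,l,a^T,l,a^T,\dots,l,a^T$. For $h=g$ or $h=a^T$, the function $\psi_h(x):=|\delta(x,xh)-\kappa(h)|$ is invariant under $K\cap hKh\inv$, and $\|\psi_h\|_1=o(n)$ by Kingman's theorem. Hence
\[
\int\Phi(x)\psi_g(x)\,dx=o(n),\qquad \int\Phi(x)\psi_{a^T}(xg_il)\,dx=o(n)\quad(1\le i\le J).
\]
Together with Lemma~\ref{lem:loops}(d) and the triangle inequality, this gives
\begin{equation}\label{eq:short}
\int\Phi(x)\delta(x,xz)\,dx\le\big(\kappa(g)+J\kappa(a^T)\big)\int\Phi+o(n).
\end{equation}
Since $|f|$ is $K^0K^+$-invariant, the same lemma gives $\int\Phi(x)|f(xz)|\,dx\le C_1^J\|f\|_1$.

\medskip\noindent\textbf{Step 3: conclusion.}
The function $f$ is $(K\cap L)$-invariant, so $\int\Phi f=\langle P_{K\cap L}\Phi,f\rangle$ is bounded by Step 1. With Step 2, it follows that $\int\Phi(x)(f(x)-f(xz))\,dx$ is bounded.

On the other hand, by Proposition~\ref{prop:potential} and \eqref{eq:short}, this integral is at least
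\[
\big(\chi(z)-\kappa(g)-J\kappa(a^T)\big)\int\Phi-o(n).
\]
We have $\chi(a^T)=\kappa(a^T)$, so \eqref{eq:extremal} and the minimality of $g$ yield
\[
\chi(z)-\kappa(g)-J\kappa(a^T)=J\chi(l)+\chi(g)-\kappa(g)\ge s\big(J\nu_Q(l)-\nu_L(g)\big)\ge s\big(\tfrac12J\eps n-\nu_L(b)\big).
\]
The integral thus tends to infinity, a contradiction. \qed

\section{Subgroups that are unbounded at every place}\label{sec:unbounded}

In this section, $\Lambda\le\Gamma$ is commensurated and unbounded in $G_v$ for every $v\in S$. Let $H:=\Gamma\ssl\Lambda$, and let $U$ be the closure of $\Lambda$ in $H$.

We use two theorems of Shalom. First, a compactly generated, second countable, locally compact group without property (T) has a continuous unitary representation with non-zero first reduced cohomology \cite[Theorem~6.1]{Sh}. Second, let $\Gamma$ be an irreducible square-integrable lattice in a product of at least two compactly generated groups. If a unitary representation of $\Gamma$ has non-zero first reduced cohomology, then some non-zero subrepresentation extends continuously to the product and factors through a single factor \cite[Theorem~4.1]{Sh}. Our lattice is square-integrable by \cite{LMR} and (G3).

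\begin{prop}\label{prop:T}
The group $H$ has property (T).
\end{prop}

\begin{proof}
If $|S|=1$, then $\Gamma$ already has property (T). Suppose that $|S|\ge2$ and that $H$ does not have property (T). Then some continuous unitary representation $\sigma$ has $\ol H{}^1(H,\sigma)\ne0$. As $\Gamma$ has finite abelianization, we may assume that $\sigma$ has no non-zero invariant vectors. Lemma~\ref{lem:average}, applied to the associated affine action, shows that $\ol H{}^1(\Gamma,\sigma)\ne0$.

There is thus a non-zero closed $\Gamma$-invariant subspace on which the action extends continuously to some $G_v$. This subspace is $H$-invariant, so it contains a non-zero vector fixed by an open subgroup of $U$. The vector is fixed by a finite index subgroup of $\Lambda$, which is unbounded in $G_v$. By the Howe--Moore theorem it is fixed by $G_v$, and hence by $H$, a contradiction.
\end{proof}

\begin{thm}\label{thm:unbounded}
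The subgroup $\Lambda$ has finite index in $\Gamma$.
\end{thm}

\begin{proof}
The function $D(g):=\int_Y\delta(x,xg)\,dx$ is subadditive and locally bounded on $G$. By Theorem~\ref{thm:drift} and the Cartan decomposition, $D(g)=o(|g|)$.

Let $\sigma$ be the conjugation representation of $H$ on $L^2(H)$, where $U$ has measure $1$. Induce $\sigma|_\Gamma$ to a representation $\pi_\sigma$ of $G$, and consider its unit vector $\eta(x):=1_{U(x)}$. By Jensen's inequality,
\[
\langle\pi_\sigma(g)\eta,\eta\rangle=\int_Ye^{-d(U(x),U(xg))}\,dx\ge e^{-D(g)}.
\]
For every compactly supported probability measure $\mu$ on $G$, we get $\langle\pi_\sigma(\mu)^n\eta,\eta\rangle\ge e^{-o(n)}$, so $\|\pi_\sigma(\mu)\|=1$. Hence $\pi_\sigma$ has asymptotically invariant unit vectors $\eta_n$, which we may take to be $K$-invariant.

The spectral gap on $Y$ forces the functions $x\mapsto\|\eta_n(x)\|$ to converge to $1$ in $L^2(Y)$, so $\|\eta_n(1)\|\to1$. For $\gamma\in\Gamma$, the vector $\sigma(\gamma)\eta_n(1)-\eta_n(1)$ is the value at $1$ of $\pi_\sigma(\gamma)\eta_n-\eta_n$. The latter is invariant under $K\cap\gamma K\gamma\inv$ and tends to $0$ in $L^2$, so its value at $1$ tends to $0$. Thus the functions $|\eta_n(1)|^2\in L^1(H)$ are asymptotically $\Gamma$-invariant. Averaging them over $U$ preserves their $L^1$-norms. By Lemma~\ref{lem:average}, the square roots of the averages are almost invariant vectors for $H$ in $L^2(H)$.

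By Proposition~\ref{prop:T}, there is a non-zero conjugation invariant $\xi\in L^2(H)$. The function $\xi*\xi^*$ is continuous, conjugation invariant, positive at $1$, and vanishes at infinity. So $H$ has a compact conjugation invariant neighborhood of $1$. The conjugates of an open subgroup contained in this neighborhood are uniformly commensurate. By the theorem of Schlichting and Bergman--Lenstra \cite{Sch,BL}, $H$ therefore has a compact open normal subgroup. Its preimage in $\Gamma$ is normal and commensurate with $\Lambda$. It is infinite, so it has finite index.
\end{proof}

\section{Subgroups that are bounded at a place}\label{sec:bounded}

In this section $S=\{v,w\}$, and $\Lambda\le\Gamma$ is an infinite commensurated subgroup that is bounded in $G_w$. It is then unbounded in $G_v$.

Let $H$ be the closure of $\Gamma$ in $(\Gamma\ssl\Lambda)\times G_w$, and let $q:H\to G_w$ be the projection. The closure $U$ of $\Lambda$ is compact open in $H$, and $\Gamma\cap U=\Lambda$. By Lemma~\ref{lem:comm}(3), the group $K_w:=q(U)$ is open, so $q$ is open and surjective. Put
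\[
N:=\ker q,\qquad H_0:=q\inv(K_w)=NU,\qquad \Gamma_0:=\Gamma\cap H_0 .
\]
Then $\Gamma_0$ is a $\{v\}$-arithmetic lattice in $G_v$ and is dense in $H_0$. We will show that $H_0$ is compact.

\subsection{Amenability}

\begin{prop}\label{prop:amenable}
The group $H_0$ is amenable.
\end{prop}

\begin{proof}
It suffices to show that $N$ is amenable. Dividing $H$ by the amenable radical of $N$, we may assume that $N$ has no non-trivial closed amenable normal subgroup, and we must show that $N$ is trivial.

Apply Proposition~\ref{prop:stable} to some $a=a_j\in G_w$. As $G_v\le Q$, we may regard $E$ as a $\Gamma$-equivariant map $G_w\to\Sub(H)$. The elements $h\in H$ with $E(q(h)x)=hE(x)h\inv$ almost everywhere form a closed subgroup containing $\Gamma$, so they make up all of $H$. In particular, $N$ normalizes $E(x)$ for almost every $x$. The amenable normal subgroup $E(x)\cap N$ of $N$ is then trivial. Hence $E(x)$ lies in the centralizer $Z$ of $N$ in $H$.

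For $\gamma\in\Gamma$, we have
\[
d(U,\gamma U\gamma\inv)\ge\log|K_w:K_w\cap\gamma K_w\gamma\inv|\ge C\inv|\gamma|_w-C,
\]
so $\kappa(a)>0$. If $Z$ were finite, the integrand in Proposition~\ref{prop:stable}(3) would be the coboundary of the bounded function $\log|E(x)\cap U(x)|$, forcing $\kappa(a)=0$. Thus $Z$ is infinite. Since $Z\cap N$ is trivial, $q(Z)$ is an infinite normal subgroup of $G_w$, and hence equals $G_w$. It follows that $H=NZ$ and $H/Z\simeq N$.

Let $\Lambda':=\Gamma\cap UZ$, the preimage of a compact open subgroup of $H/Z$. It contains $\Lambda$, so it is unbounded in $G_v$. It is dense in $UZ$, which maps onto $G_w$, so it is also unbounded in $G_w$. By Theorem~\ref{thm:unbounded}, $\Lambda'$ has finite index in $\Gamma$. Therefore $N\simeq H/Z$ is compact, hence amenable, hence trivial.
\end{proof}

\subsection{Property (T)}

Put $X:=\Gamma_0\bs G_v$ and $\rho_0(x):=\min_{\gamma\in\Gamma_0}|\gamma\inv x|_v$. The space $L^2(X)$ consists of the $K_w$-invariant vectors of $L^2(Y)$, so $\rho_0$ has finite moments, as in (G3). When an element of $\Gamma$ appears as the argument of a function on $G_v$, we mean its image in $G_v$.

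Let $\sigma$ be a continuous unitary representation of $H_0$ on $\mc H$. A \defbold{section} is a $\Gamma_0$-equivariant map $G_v\to\mc H$ that is square-integrable over $X$. The group $G_v$ acts unitarily on sections by right translation, again denoted by $\pi$. For a $U$-fixed vector $\xi$, define
\[
\|\xi\|_*:=\sup_{\gamma\in\Gamma_0}\frac{\|\sigma(\gamma)\xi-\xi\|}{1+|\gamma|_v}.
\]
Let $f_\xi(x)$ be the average of $\sigma(\gamma)\xi$ over the finitely many $\gamma\in\Gamma_0$ that minimize $|\gamma\inv x|_v$. This is a section, right invariant under $K\cap G_v$, and
\begin{equation}\label{eq:lip}
\|f_\xi(x)-f_\xi(x')\|\le2\|\xi\|_*\big(1+\rho_0(x)+|x\inv x'|_v\big).
\end{equation}

For $y\in H$, the set $H_0yH_0=H_0yU$ is a finite disjoint union of cosets $H_0\gamma_i$ with $\gamma_i\in\Gamma$. The Hecke operator $T_y$ on $L^2(X)$ sends $\psi$ to the average of the functions $\psi(\gamma_ix)$. It is a contraction, fixes the constants and commutes with $G_v$. By (G2), its norm on $L^2_0(X)$ tends to $0$ as $q(y)\to\infty$.

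Let $\mc H^y$ be the space of maps $F:H_0yH_0\to\mc H$ with $F(hy')=\sigma(h)F(y')$ for $h\in H_0$, where $\|F\|^2$ is the average of the numbers $\|F(\gamma_i)\|^2$. Right translation defines a continuous unitary representation $\sigma^y$ of $H_0$ on $\mc H^y$. A section $f$ of $\sigma$ gives a section $f^y$ of $\sigma^y$ by the rule $f^y(x)(\gamma_i):=f(\gamma_ix)$. The map $f\mapsto f^y$ is an isometry commuting with $G_v$.

\begin{lem}\label{lem:contract}
There are $y\in H$ and $C>0$ with the following property. For every $\sigma$ and every $U$-fixed vector $\xi$, the vector $\xi':=P_Uf_\xi^y(1)\in\mc H^y$ satisfies
\[
\|\xi'\|_*\le\tfrac12\|\xi\|_*\qquad\text{and}\qquad\|f_{\xi'}-f_\xi^y\|_2\le C\|\xi\|_* .
\]
\end{lem}

\begin{proof}
By homogeneity, we may assume that $\|\xi\|_*\le1$. Write $f:=f_\xi$. All choices below are independent of $\sigma$ and $\xi$.

Let $\Sigma$ be a finite symmetric generating set of $\Gamma$ containing $1$, and put $W:=\bigcap_{t\in\Sigma}tUt\inv$. For $t\in\Sigma$, write $tUt\inv=\bigsqcup_jW\lambda_{t,j}$ with $\lambda_{t,j}\in\Gamma$. Let $\Delta$ be the finite set of all elements $\lambda_{t,j}t$. By Lemma~\ref{lem:comm}(1), some $\lambda\in\Lambda\cap W$ generates an unbounded subgroup of $G_v$. For $\alpha,\alpha'\in\Delta$ and $m\ge1$, put
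\[
\Psi_m(x):=\Big\|\frac1m\sum_{i=0}^{m-1}\big(f(x\lambda^i\alpha)-f(x\lambda^i\alpha')\big)\Big\|^2 .
\]
Let $\eps>0$.

\medskip\noindent\textbf{Choice of $m$.}
The function $\psi(g):=\|\pi(g)f-f\|_2^2$ on $G_v$ is conditionally negative definite and bi-invariant under $K\cap G_v$. By \eqref{eq:lip}, it is at most $C(1+|g|_v)^2$. The set $\mc K$ of all such functions is compact under pointwise convergence. For $\psi\in\mc K$ with associated representation $\tau$ and cocycle $c$, the quantity
\[
I_m(\psi):=\Big\|\frac1m\sum_{i=0}^{m-1}\tau(\lambda)^i\big(c(\alpha)-c(\alpha')\big)\Big\|^2
\]
is a fixed linear combination of values of $\psi$, so it is continuous on $\mc K$. For our $\psi$, it equals $\int_X\Psi_m$.

As $G_v$ is perfect, $c$ takes values orthogonal to the $G_v$-fixed vectors. By the Howe--Moore theorem and the mean ergodic theorem, $I_m\to0$ pointwise on $\mc K$. The convergence is monotone along the powers of $2$, so by Dini's theorem it is uniform along them. We can thus fix $m$ such that $\int_X\Psi_m\le\eps$ for all $\alpha,\alpha'\in\Delta$.

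\medskip\noindent\textbf{Choice of $y$.}
The function $\Psi_m$ is invariant under a fixed open subgroup of $G_v$, and by \eqref{eq:lip} its $L^2$-norm is uniformly bounded. Evaluation at $1$ is a bounded functional on such functions. If $q(y)$ is far enough from $1$, we therefore have
\begin{equation}\label{eq:hecke}
(T_zT_y\Psi_m)(1)\le2\eps\qquad\text{for all }z\in H .
\end{equation}
Note that $T_y\Psi_m$ is the function defined like $\Psi_m$, with $f^y$ in place of $f$.

\medskip\noindent\textbf{The first inequality.}
Define $F_0:H\to\mc H^y$ by $F_0(h\gamma):=\sigma^y(h)f^y(\gamma)$ for $h\in H_0$ and $\gamma\in\Gamma$. This is well defined because $\Gamma\cap H_0=\Gamma_0$. Put $F(z):=\int_UF_0(zu)\,du$, so that $F(h)=\sigma^y(h)\xi'$ for $h\in H_0$. For $t\in\Sigma$, the vector $F(zt)$ is an average of the vectors
\[
F_W(z,\alpha):=\int_WF_0(zu\alpha)\,du\qquad(\alpha=\lambda_{t,j}t\in\Delta).
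\]
Since $\lambda\in W$, we have $F_W(z,\alpha)=F_W(z,\lambda^i\alpha)$ for all $i$. Write $zu=h_u\gamma_u$ with $h_u\in H_0$ and $\gamma_u\in\Gamma$. Averaging over $0\le i<m$ gives
\[
\|F_W(z,\alpha)-F_W(z,\alpha')\|^2\le\int_W(T_y\Psi_m)(\gamma_u)\,du\le|U:W|\,(T_zT_y\Psi_m)(1).
\]
The last step holds because the coset $H_0zu$ is uniformly distributed in $H_0\bs H_0zH_0$ as $u$ ranges over $U$. By \eqref{eq:hecke}, we get $\|F(zt)-F(z)\|^2\le2\eps|U:W|$ for all $z\in H$ and $t\in\Sigma$. An element $\gamma\in\Gamma_0$ has word length at most $C(1+|\gamma|_v)$ in $\Gamma$. Hence $\|\xi'\|_*\le C\sqrt\eps$ with $C$ independent of $\eps$, and we fix $\eps$ to make this at most $\frac12$.

\medskip\noindent\textbf{The second inequality.}
The vector $f^y(1)$ is fixed by an open subgroup $W'\le U$ depending only on $y$. Writing $U=\bigsqcup_j\lambda_jW'$ with $\lambda_j\in\Lambda$, we see that $\xi'$ is the average of the vectors $f^y(\lambda_j)$. So $\|\xi'-f^y(1)\|\le C$ by \eqref{eq:lip}.

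If $\gamma\in\Gamma_0$ minimizes $|\gamma\inv x|_v$, then equivariance and \eqref{eq:lip} give $\|f^y(\gamma)-f^y(x)\|\le C(1+\rho_0(x))$. Also $\|\sigma^y(\gamma)\xi'-f^y(\gamma)\|=\|\xi'-f^y(1)\|$. Thus $\|f_{\xi'}(x)-f^y(x)\|\le C(1+\rho_0(x))$, which is square-integrable.
\end{proof}

\begin{prop}\label{prop:T0}
The group $H_0$ has property (T).
\end{prop}

\begin{proof}
Let $\xi$ be a $U$-fixed vector in a representation $\sigma$. Iterating Lemma~\ref{lem:contract}, we obtain $U$-fixed vectors $\xi_0=\xi,\xi_1,\xi_2,\dots$ in successive representations, with $\|\xi_j\|_*\le2^{-j}\|\xi\|_*$ and
\[
\|\pi(g)f_{\xi_j}-f_{\xi_j}\|_2\le\|\pi(g)f_{\xi_{j+1}}-f_{\xi_{j+1}}\|_2+2C\|\xi_j\|_*\qquad(g\in G_v).
\]
For fixed $g$, the left side tends to $0$ as $j\to\infty$, by \eqref{eq:lip}. Summing over $j$, we find that the $G_v$-orbit of $f_\xi$ has diameter at most $4C\|\xi\|_*$.

Now suppose that $\sigma$ has asymptotically invariant unit vectors $\zeta_n$; we may take them to be $U$-fixed. Since $\|\sigma(\gamma)\zeta_n-\zeta_n\|\le2$ and $\Gamma_0$ is discrete in $G_v$, we have $\|\zeta_n\|_*\to0$. By dominated convergence, $\|f_{\zeta_n}\|_2\to1$. For large $n$, the circumcenter of the orbit of $f_{\zeta_n}$ is therefore a non-zero $G_v$-invariant section. It is constant, and its value is fixed by $\Gamma_0$, hence by $H_0$.
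\end{proof}

\begin{thm}\label{thm:bounded}
The subgroup $\Lambda$ has finite index in $\Gamma_0$.
\end{thm}

\begin{proof}
By Propositions~\ref{prop:amenable} and~\ref{prop:T0}, the group $H_0$ is compact. So $|\Gamma_0:\Lambda|=|H_0:U|$ is finite.
\end{proof}

\section{Classification of completions}

\begin{thm}\label{thm:main}
Let $\Lambda\le\Gamma$ be infinite and commensurated, and let $S'$ be the set of $v\in S$ such that $\Lambda$ is unbounded in $G_v$. Then $S'$ is non-empty and $\Lambda$ is $S'$-arithmetic.
\end{thm}

\begin{proof}
The set $S'$ is non-empty because $\Gamma$ is discrete in $G$. As $\Lambda$ is bounded at the other places, we may pass to a finite index subgroup and assume that $\Lambda\le\Gb(\mc O_{S'})$.

If the $S'$-rank is at least two, apply Theorem~\ref{thm:unbounded} to the group $\Gamma\cap\Gb(\mc O_{S'})$. Otherwise $S'=\{v\}$, and there is some $w\in S\setminus S'$. In that case, apply Theorem~\ref{thm:bounded} to the group $\Gamma\cap\Gb(\mc O_{\{v,w\}})$.
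\end{proof}

\begin{cor}\label{cor:completions}
Let $\phi:\Gamma\to H$ be a completion. Then either $H$ is discrete and $\ker\phi$ is finite, or there are a subset $T\subsetneq S$ and a quotient map $\psi:H\to\prod_{v\in T}G_v/Z(G_v)$ with compact kernel such that $\psi\circ\phi$ is the diagonal map.
\end{cor}

\begin{proof}
Let $U\in\U(H)$ and $\Lambda:=\phi\inv(U)$. If $\Lambda$ is finite, then $U=\ol{\phi(\Lambda)}$ is finite, and the first alternative holds.

Otherwise $\Lambda$ is $S'$-arithmetic by Theorem~\ref{thm:main}. Put $T:=S\setminus S'$. The diagonal map makes $H':=\prod_{v\in T}G_v/Z(G_v)$ a completion of $\Gamma$ in which the preimages of compact open subgroups are commensurate with $\Lambda$. By \cite[Theorem~5.4]{RW}, both $H$ and $H'$ are quotients of the Belyaev completion of $(\Gamma,\Lambda)$ by compact normal subgroups, compatibly with the maps from $\Gamma$. The group $H'$ has no non-trivial compact normal subgroup, so the first kernel is contained in the second. This gives $\psi$.
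\end{proof}

\begin{thebibliography}{99}

\bibitem{AGP} J.~S. Athreya, A.~Ghosh and A.~Prasad. Ultrametric logarithm laws, II. {\em Monatsh. Math.}, 167:333--356, 2012.

\bibitem{BW} U.~Baumgartner and G.~A. Willis. Contraction groups and scales of automorphisms of totally disconnected locally compact groups. {\em Israel J. Math.}, 142:221--248, 2004.

\bibitem{BL} G.~M. Bergman and H.~W. Lenstra, Jr. Subgroups close to normal subgroups. {\em J. Algebra}, 127:80--97, 1989.

\bibitem{CM} P.-E. Caprace and N.~Monod. Future directions in locally compact groups. arXiv:1801.05187.

\bibitem{CHH} M.~Cowling, U.~Haagerup and R.~Howe. Almost $L^2$ matrix coefficients. {\em J. Reine Angew. Math.}, 387:97--110, 1988.

\bibitem{CS} D.~Creutz and Y.~Shalom. A normal subgroup theorem for commensurators of lattices. {\em Groups Geom. Dyn.}, 8:789--810, 2014.

\bibitem{FMvL} D.~Fisher, M.~Mj and W.~van Limbeek. Commensurators of normal subgroups of lattices. arXiv:2202.04027.

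\bibitem{KM} D.~Y. Kleinbock and G.~A. Margulis. Logarithm laws for flows on homogeneous spaces. {\em Invent. Math.}, 138:451--494, 1999.

\bibitem{LMR} A.~Lubotzky, S.~Mozes and M.~S. Raghunathan. The word and Riemannian metrics on lattices of semisimple groups. {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 91:5--53, 2000.

\bibitem{Mar} G.~A. Margulis. {\em Discrete subgroups of semisimple Lie groups}. Springer-Verlag, Berlin, 1991.

\bibitem{MT} A.~Mohammadi and N.~Tamam. Property $(\tau)$ in positive characteristic. arXiv preprint.

\bibitem{Pink} R.~Pink. Compact subgroups of linear algebraic groups. {\em J. Algebra}, 206:438--504, 1998.

\bibitem{Pr} G.~Prasad. Elementary proof of a theorem of Bruhat--Tits--Rousseau and of a theorem of Tits. {\em Bull. Soc. Math. France}, 110:197--202, 1982.

\bibitem{RW} C.~D. Reid and P.~R. Wesolek. Homomorphisms into totally disconnected, locally compact groups with dense image. {\em Forum Math.}, 31:685--701, 2019.

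\bibitem{Sch} G.~Schlichting. Operationen mit periodischen Stabilisatoren. {\em Arch. Math.}, 34:97--99, 1980.

\bibitem{Sh} Y.~Shalom. Rigidity of commensurators and irreducible lattices. {\em Invent. Math.}, 141:1--54, 2000.

\bibitem{SVW} Y.~Shalom, T.~N. Venkataramana and G.~A. Willis. The Margulis--Zimmer conjecture for non-uniform arithmetic groups. arXiv:2607.17078.

\bibitem{SW} Y.~Shalom and G.~A. Willis. Commensurated subgroups of arithmetic groups, totally disconnected groups and adelic rigidity. {\em Geom. Funct. Anal.}, 23:1631--1683, 2013.

\bibitem{Tits} J.~Tits. Free subgroups in linear groups. {\em J. Algebra}, 20:250--270, 1972.

\bibitem{Ven} T.~N. Venkataramana. On Zariski dense subgroups of arithmetic groups. {\em J. Algebra}, 108:325--339, 1987.

\bibitem{Wil} G.~Willis. The structure of totally disconnected, locally compact groups. {\em Math. Ann.}, 300:341--363, 1994.

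\bibitem{Zim} R.~J. Zimmer. Actions of semisimple groups and discrete subgroups. In {\em Proceedings of the International Congress of Mathematicians (Berkeley, 1986)}, pages 1247--1258. Amer. Math. Soc., 1987.

\end{thebibliography}

\end{document}
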